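\documentclass[12pt]{amsproc}

\usepackage{amsmath,amssymb,setspace}
\usepackage[colorlinks, linkcolor=red, citecolor=blue, urlcolor=blue]{hyperref}

\allowdisplaybreaks

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\wG}{\widetilde{\Gamma}}
\newcommand{\FP}{{\rm FP}}
\newcommand{\cd}{{\rm cd}}
\newcommand{\hd}{{\rm hd}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{proposition}[thm]{Proposition}

\title[Groups of homological dimension one]{Groups of homological dimension one are locally free}
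\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a group has homological dimension at most one if and only if it is locally free. This answers a question of Bieri, and was previously known for groups satisfying the Atiyah Conjecture. The proof lifts finite pieces of the group to an abelian extension over which von Neumann dimensions are integers. As an application, every amenable group of type $\FP_2$ and cohomological dimension two is a solvable Baumslag-Solitar group. This answers a question of Chung and Thom for groups of type $\FP_2$.
\end{abstract}

\maketitle

\onehalfspace

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a group and let $I_\Gamma \subset \Z\Gamma$ be its augmentation ideal. The cohomological dimension $\cd(\Gamma)$ is at most one when $I_\Gamma$ is projective. The homological dimension $\hd(\Gamma)$ is at most one when $I_\Gamma$ is flat, that is, when $H_2(\Gamma,\cM)=0$ for every $\Z\Gamma$-module $\cM$. By the theorems of Stallings \cite{stallings} and Swan \cite{swan}, the first condition characterizes free groups. The second condition holds more generally if $\Gamma$ is \emph{locally free}, meaning that all its finitely generated subgroups are free. In the 1970's, Bieri \cite{bieri} asked whether there are any other examples. Our main result, Theorem \ref{main}, says that there are none:
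\begin{equation} \label{eqmain}
\hd(\Gamma) \leq 1 \quad \Longleftrightarrow \quad \Gamma \mbox{ is locally free.}
\end{equation}

The equivalence is easy for finitely presented groups, because finitely presented flat modules are projective. The difficulty lies in excluding an infinite sequence of independent relations. Kropholler-Linnell-L\"uck \cite{kll} saw that the Atiyah Conjecture excludes it, and proved \eqref{eqmain} for all groups satisfying that conjecture. This covers locally indicable groups, by work of Jaikin-Zapirain and L\'opez-\'Alvarez \cite{jzla}. Earlier, Dicks-Linnell \cite{dickslinnell} had treated two-generator left-orderable groups. See \cite{emmanouil} for a survey and \cite{bk} for other coefficient rings. The general case is recorded as an open conjecture in \cite{fisherng}. An argument that does not depend on the Atiyah Conjecture seems all the more desirable now that the closely related Zero Divisor Conjecture has been disproved over $\mathbb F_2$ \cite{openai}.

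Our starting point is the work of Chung and Thom \cite{ct}, who used the von Neumann rank and the entropy of algebraic actions to study amenable groups of small dimension. They asked whether the von Neumann rank is integral for torsionfree amenable groups \cite[Question 2.1]{ct}, and whether an amenable group of cohomological dimension two can be generated by two elements \cite[Question 8.6]{ct}. The second question is to be read for finitely generated groups, as the group $\Q$ shows. The expected answer is that such a group is a Baumslag-Solitar group $BS(1,k)=\langle a,b \mid bab^{-1}=a^k\rangle$. This is known for solvable groups \cite{gildenhuys} and for elementary amenable groups \cite{kll}, and Degrijse \cite{degrijse} proved it whenever $\Z\Gamma$ has no zero-divisors.

A countable group of homological dimension one has cohomological dimension at most two \cite[Theorem 4.6]{bieri}, so \eqref{eqmain} settles one case of this problem directly. It also settles the case of groups of type $\FP_2$, and in particular of finitely presented groups. We show in Theorem \ref{amenable} that
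\begin{equation*}
\Gamma \mbox{ amenable of type } \FP_2, \ \ \cd(\Gamma)=2 \quad \Longrightarrow \quad \Gamma \cong BS(1,k) \mbox{ for some } k \neq 0,
\end{equation*}
with no hypothesis on $\Z\Gamma$. We do not decide the case of finitely generated amenable groups that have homological dimension two and are not of type $\FP_2$.

The proof of \eqref{eqmain} does not attempt to show that von Neumann dimensions over $\Gamma$ are integers. Instead, we attach an independent random phase to every edge of a Cayley graph of $\Gamma$. This replaces $\Gamma$ by the abelian extension that appears in the Magnus embedding \cite{magnus}. Matrices over the extension become random operators which are covariant under gauge transformations, and this symmetry forces their kernels to have integral dimension (Theorem \ref{integral}). Flatness of $I_\Gamma$ allows us to lift any finite set of relations from $\Gamma$ to the extension. The chain argument of \cite{kll} can then be carried out there.

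\section{The von Neumann dimension and random operators}

Modules are left modules, except for coefficient modules in homology, which are right modules. Vectors are rows, and matrices and operators act from the right. Inner products are linear in the first variable.

Let $G$ be a countable group with von Neumann algebra $L(G)$. Let $V \subset \ell^2(G)^k$ be a closed subspace that is invariant under left translation, and let $P$ be the orthogonal projection onto $V$. The \emph{von Neumann dimension} of $V$ is
$$\dim_{L(G)} V := \sum_{j=1}^k \langle \delta_1^{(j)}P, \delta_1^{(j)} \rangle \in [0,k],$$
where $\delta_1^{(j)}$ is the point mass at the identity in the $j$-th summand. We need the following properties, see \cite[Chapters 1 and 6]{luck}.
\begin{enumerate}
\item \label{faithful} If $V \subsetneq V'$, then $\dim_{L(G)} V < \dim_{L(G)} V'$.
\item \label{additive} If $T$ is a bounded equivariant operator defined on $V$, then
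$$\dim_{L(G)} V = \dim_{L(G)} \ker(T) + \dim_{L(G)} \overline{{\rm im}(T)}.$$
\item \label{modules} The dimension extends additively to all $L(G)$-modules, and a non-zero submodule of a projective module has positive dimension.
\end{enumerate}
The $\ell^2$-Betti numbers of $G$ are $\beta_i^{(2)}(G) := \dim_{L(G)} H_i(G,L(G))$.

Now let $\Gamma$ be a group generated by $s_1,\dots,s_d$. Let $e_1,\dots,e_d$ be the standard basis of $\Z\Gamma^d$ and consider the exact sequence
\begin{equation} \label{relmod}
0 \to \cR \to \Z\Gamma^d \stackrel{\partial}{\to} I_\Gamma \to 0, \qquad \partial(e_i) = s_i-1.
\end{equation}
The set $E := \{v e_i \mid v \in \Gamma, 1 \leq i \leq d\}$ is a $\Z$-basis of $\Z\Gamma^d$, and we regard elements of $\Z\Gamma^d$ as finitely supported functions on $E$. Geometrically, $ve_i$ is the edge from $v$ to $vs_i$ in the Cayley graph, and $\partial$ is the boundary map. We form the semidirect product
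$$\wG := \Z\Gamma^d \rtimes \Gamma, \qquad (f,g)(f',g') = (f+gf',gg'),$$
and, for an integer $n \geq 1$, the subgroup
$$\Gamma_n := \{(f,g) \in \wG \mid \partial f = n(g-1)\}.$$
The group $\Gamma_1$ is the image of the Magnus embedding. Only the case $n=1$ is needed for \eqref{eqmain}, but the general case requires no extra work.

The Pontryagin dual of $\Z\Gamma^d$ is $X := (S^1)^E$. Its Haar measure is preserved by the algebraic action $(\gamma t)_e := t_{\gamma^{-1}e}$. Let $\cT \supset X$ be the group of all $t \in (\C^\times)^E$ that have all but finitely many coordinates in $S^1$. For $t \in \cT$ and $f \in \Z\Gamma^d$ we put $t^f := \prod_e t_e^{f(e)}$. The formula
$$\delta_v \, \pi_t(f,g) := t^{vf}\, \delta_{vg}, \qquad v \in \Gamma,$$
defines a right action of $\wG$ on $\ell^2(\Gamma)$ by bounded operators.

Until the end of Section \ref{values} we fix a $k \times l$-matrix $A$ over $\C\Gamma_n$. We set
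$$W(t) := \ker\left(\pi_t(A) \colon \ell^2(\Gamma)^k \to \ell^2(\Gamma)^l\right), \qquad \beta(t) := \sum_{j=1}^k \langle \delta_1^{(j)} P_{W(t)}, \delta_1^{(j)} \rangle,$$
where $P_{W(t)}$ is the orthogonal projection onto $W(t)$.

A uniformly bounded family of operators $(T_t)_{t \in X}$ is called Borel if its matrix coefficients are Borel functions. In this case the projections onto the kernels form a Borel family too, since they are the strong limits of $(1-\varepsilon T_tT_t^*)^j$ for a small $\varepsilon>0$. In particular, $\beta$ is a Borel function on $X$.

For $\lambda \in \C^\times$ and $a \in \Z\Gamma^d$, let $\lambda^{(a)} \in \cT$ be the point with coordinates $\lambda^{a(e)}$. We put
$$\kappa := \sum_{i=1}^d (s_i^{-1}e_i - e_i) \in \Z\Gamma^d.$$
Let $Q$ be the projection of $\ell^2(\Gamma)^k$ onto the span of $\delta_1^{(1)},\dots,\delta_1^{(k)}$, and let $D_\mu := 1+(\mu-1)Q$ for $\mu \in \C^\times$.

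\begin{lem} \label{symmetries}
With this notation, the following hold.
\begin{enumerate}
\item[(i)] The kernel of $A$ on $\ell^2(\wG)^k$ has von Neumann dimension $\int_X \beta(t)\,dt$.
\item[(ii)] For $\gamma \in \Gamma$, the space $W(\gamma t)$ is the left translate of $W(t)$ by $\gamma$.
\item[(iii)] For $\lambda \in \C^\times$, we have $W(\lambda^{(\kappa)} t) = W(t) D_{\lambda^n}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The map $\delta_{(f,v)} \mapsto (t \mapsto t^f \delta_v)$ extends to a unitary from $\ell^2(\wG)$ to $L^2(X,\ell^2(\Gamma))$. It turns right multiplication by $A$ into the pointwise action of $\pi_t(A)$. Hence it turns the projection onto the kernel into the pointwise action of $P_{W(t)}$. The point mass at the identity becomes the constant function $\delta_1$, and the formula follows.

(ii) Since $(\gamma t)^{\gamma v f} = t^{vf}$, left translation by $\gamma$ intertwines $\pi_t$ and $\pi_{\gamma t}$.

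(iii) For $f \in \Z\Gamma^d$, the number $\sum_e \kappa(e) f(e)$ is the coefficient of $1$ in $\partial f$. If $(f,g) \in \Gamma_n$, then $\partial(vf) = n(vg-v)$. So replacing $t$ by $\lambda^{(\kappa)}t$ multiplies $t^{vf}$ by $\lambda^n$ if $vg=1$, and by $\lambda^{-n}$ if $v=1$. Therefore $\pi_{\lambda^{(\kappa)}t}(A) = D_{\lambda^n}^{-1} \pi_t(A) D_{\lambda^n}$, where the last factor denotes the corresponding operator on $\ell^2(\Gamma)^l$.
\end{proof}

Part (i) is the usual Fourier transform for wreath products, compare \cite{dicksschick}. Part (iii) is the gauge symmetry. It is the only place where we use that the entries of $A$ are supported on $\Gamma_n$.

\section{Rational families of subspaces}

When finitely many coordinates of $t$ are varied, $W(t)$ moves inside a finite-dimensional Grassmannian. In this section we set up Pl\"ucker coordinates for this motion.

Let $B$ be a finite set. A statement holds for \emph{generic} $z \in (\C^\times)^B$ if it holds outside the zero set of a non-zero polynomial. Such a statement holds for almost every $z \in (S^1)^B$. A polynomial map from $\C^B$ to a finite-dimensional vector space is \emph{primitive} if its coordinates have greatest common divisor $1$. Since $\C[z]$ is factorial, two primitive maps that are proportional at generic points differ by a non-zero constant. For a non-zero decomposable vector $w = w_1 \wedge \dots \wedge w_m$, we write $[w]$ for the span of $w_1,\dots,w_m$. Exterior powers of Hilbert spaces carry their standard inner product.

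\begin{definition}
Let $V(z)$, $z \in (\C^\times)^B$, be closed subspaces of a Hilbert space. A \emph{chart} for this family is a triple $(V_0,U,p)$, where $V_0$ is a closed subspace, $U$ is a finite-dimensional subspace orthogonal to $V_0$, and $p \colon \C^B \to \bigwedge^m U$ is a primitive polynomial map. We require that, for generic $z$, the vector $p(z)$ is non-zero and decomposable and
$$V(z) = V_0 \oplus [p(z)].$$
\end{definition}

\begin{lem} \label{unique}
If $(V_0,U,p)$ and $(V_0',U',p')$ are charts for the same family, then $\|p'(z)\| = C\|p(z)\|$ for some constant $C>0$ and all $z$.
\end{lem}
\begin{proof}
For generic $z$, both $V_0$ and $V_0'$ have finite codimension in $V(z)$. Hence $V_0'' := V_0 \cap V_0'$ has finite codimension in each of them, and its orthogonal complement $U''$ in $V_0+U+V_0'+U'$ is finite-dimensional. Let $u$ be the wedge product of an orthonormal basis of $V_0 \ominus V_0''$. The map $w \mapsto u \wedge w$ is a linear isometry on $\bigwedge^m U$, so $(V_0'',U'',u \wedge p)$ is a chart with $\|u \wedge p\| = \|p\|$. In the same way we get a chart $(V_0'',U'',u' \wedge p')$ with $\|u' \wedge p'\| = \|p'\|$. The primitive maps $u \wedge p$ and $u' \wedge p'$ are proportional at generic points, so they differ by a constant.
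\end{proof}

For a finite set $B \subset E$, we regard $(\C^\times)^B$ as the subgroup of $\cT$ whose coordinates outside $B$ are equal to $1$.

\begin{lem} \label{exist}
Let $B \subset E$ be finite. For every $t \in X$, the family $z \mapsto W(zt)$, $z \in (\C^\times)^B$, has a chart $(V_0,U,p)$ with ${\rm im}(Q) \subset U$. The degree of $p$ is bounded by a constant that depends only on $A$ and $B$.
\end{lem}
\begin{proof}
Let $S \subset \Gamma_n$ be the union of the supports of the entries of $A$. Let $\Omega \subset \Gamma$ consist of $1$ and of all $v$ such that the support of $vf$ meets $B$ for some $(f,g) \in S$. Let $\Omega' := \{vg \mid v \in \Omega, (f,g) \in S\}$. Both sets are finite, since $\Gamma$ acts freely on $E$. The operator $\pi_{zt}(A)-\pi_t(A)$ annihilates the vectors that vanish on $\Omega$, and its image lies in $\ell^2(\Omega')^l$. We put
$$V_0 := \{\xi \in W(t) \mid \xi|_\Omega = 0\}, \qquad V_1 := \{\xi \in \ell^2(\Gamma)^k \mid \xi\pi_t(A) \in \ell^2(\Omega')^l\}.$$
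Then $V_0 \subset W(zt) \subset V_1$ for all $z$. The space $V_0$ is the kernel of the map $\xi \mapsto (\xi|_\Omega,\xi\pi_t(A))$ from $V_1$ to $\ell^2(\Omega)^k \oplus \ell^2(\Omega')^l$. Hence $U := V_1 \ominus V_0$ is finite-dimensional. It contains $\ell^2(\Omega)^k$, and therefore ${\rm im}(Q)$.

Choose an orthonormal basis of $U$, and let $M(z)$ be the matrix of the restriction $\pi_{zt}(A) \colon U \to \ell^2(\Omega')^l$. Then $W(zt) = V_0 \oplus \ker M(z)$. The entries of $M(z)$ are Laurent polynomials whose exponents are bounded in terms of $S$. Let $r \leq l|\Omega'|$ be the rank of $M$ over $\C(z)$, and choose $r$ columns that are independent over $\C(z)$. For generic $z$, the kernel of $M(z)$ is the annihilator of these columns. Its Pl\"ucker coordinates are, up to sign, the $r \times r$-minors formed from these columns. We obtain $p$ by multiplying the minors by a common monomial and dividing by their greatest common divisor. This also gives the degree bound.
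\end{proof}

\begin{lem} \label{bound}
Let $U$ be a finite-dimensional Hilbert space and let $p \colon \C \to U$ be a polynomial of degree at most $N$ without zeros. Then
$$\int_{S^1} \left| \re \frac{\langle \zeta p'(\zeta),p(\zeta)\rangle}{\|p(\zeta)\|^2} \right| d\zeta \leq N,$$
where $d\zeta$ is the normalized Haar measure.
\end{lem}
\begin{proof}
Let $du$ be the invariant probability measure on the unit sphere of $U$. For $w,w' \in U$ with $w \neq 0$ we have
$$\frac{\langle w',w\rangle}{\|w\|^2} = \int \frac{\langle w',u\rangle}{\langle w,u\rangle}\,du.$$
Indeed, the integral converges absolutely, because $|z|^{-1}$ is locally integrable on $\C$. The identity is clear for $w' \in \C w$. For $w' \perp w$, the integrand changes sign under the unitary that fixes $w$ and is $-1$ on $w^\perp$.

By Tonelli's theorem, it is therefore enough to bound $\int |\re(\zeta q'(\zeta)/q(\zeta))|\,d\zeta$ by $N$ for the scalar polynomials $q = \langle p,u \rangle$, which are non-zero for almost all $u$. The function $\re(\zeta q'/q)$ is the sum, over the roots $a$ of $q$, of
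$$\re \frac{\zeta}{\zeta-a} = \frac12 + \frac12 \cdot \frac{1-|a|^2}{|\zeta-a|^2}.$$
The last fraction is zero almost everywhere or, up to sign, a Poisson kernel. So each summand has $L^1$-norm at most one.
\end{proof}

\section{Values of the von Neumann dimension} \label{values}

Let $e \in E$ and $t \in X$. Choose a chart $(V_0,U,p)$ for the one-parameter family $z \mapsto W(z^{(e)}t)$. A primitive polynomial map in one variable has no zeros, so we can define
$$\phi_e(t) := \frac{d}{dx}\Big|_{x=1} \log \|p(x)\| = \re \frac{\langle p'(1),p(1)\rangle}{\|p(1)\|^2},$$
where $x$ is a real variable. By Lemma \ref{unique}, this number does not depend on the chart. We think of $e \mapsto \phi_e(t)$ as a random flow on the Cayley graph. The plan is to show that $n\beta$ differs from the divergence of this flow by an integer.

\begin{lem} \label{flow}
Each $\phi_e$ is an integrable Borel function on $X$, and $\int_X \phi_{\gamma e} = \int_X \phi_e$ for all $\gamma \in \Gamma$.
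\end{lem}
\begin{proof}
We follow the construction of Lemma \ref{exist} with $B=\{e\}$. The sets $\Omega$ and $\Omega'$ do not depend on $t$. The spaces $V_0$ and $V_1$ are kernels of Borel families of operators, so the projection onto $U$ is Borel in $t$. Apply the Gram-Schmidt process to the projections of the standard basis vectors. This gives a Borel partition of $X$, on each piece of which $\dim U$ is constant and $U$ has a Borel orthonormal basis. The coefficients of $M(z)$ are then Borel functions of $t$. After refining the partition, the rank $r$ and the lexicographically first set of $r$ independent columns are constant on each piece. Forming minors and dividing by their greatest common divisor, which is computed by the Euclidean algorithm, are Borel operations on coefficients. Hence $\phi_e$ is Borel.

Let $p$ be the polynomial of this chart at $t$, and let $\zeta \in S^1$. Then $z \mapsto p(\zeta z)$ is the polynomial of a chart at $\zeta^{(e)}t$. Thus
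$$\phi_e(\zeta^{(e)}t) = \re \frac{\langle \zeta p'(\zeta),p(\zeta)\rangle}{\|p(\zeta)\|^2}.$$
By Lemmas \ref{exist} and \ref{bound}, the integral of $|\phi_e(\zeta^{(e)}t)|$ over $\zeta$ is bounded independently of $t$. So $\phi_e$ is integrable. Finally, Lemma \ref{symmetries} (ii) gives $\phi_{\gamma e}(\gamma t) = \phi_e(t)$, and $\Gamma$ preserves the Haar measure.
\end{proof}

We now consider the integrable Borel function
\begin{equation} \label{defc}
c(t) := n\beta(t) - \sum_{e \in E} \kappa(e)\phi_e(t) = n\beta(t) - \sum_{i=1}^d \left(\phi_{s_i^{-1}e_i}(t) - \phi_{e_i}(t)\right).
\end{equation}

\begin{proposition} \label{local}
Let $B \subset E$ be a finite set that contains the support of $\kappa$, and let $t \in X$. There is an integer $c_0$ such that $c(\zeta t) = c_0$ for almost every $\zeta \in (S^1)^B$.
\end{proposition}
\begin{proof}
Let $(V_0,U,p)$ be the chart for $z \mapsto W(zt)$ from Lemma \ref{exist}, with $p$ taking values in $\bigwedge^m U$. Let $q$ be a non-zero polynomial such that $p(z) \neq 0$ and $W(zt) = V_0 \oplus [p(z)]$ whenever $q(z) \neq 0$.

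We first show that for $e \in B$ and generic $\zeta \in (S^1)^B$,
\begin{equation} \label{partial}
\phi_e(\zeta t) = \frac{d}{dx}\Big|_{x=1} \log \|p(x^{(e)}\zeta)\|.
\end{equation}
Write $z = (z_e,z')$. By Gauss's lemma, the coordinates of $p$ are coprime in $\C(z')[z_e]$. Hence some $\C[z]$-linear combination of them is a non-zero polynomial $h(z')$. Suppose that $h(\zeta') \neq 0$ and $q(\zeta) \neq 0$. Then the one-variable polynomial $y \mapsto p(y\zeta_e,\zeta')$ has no zeros, so it is primitive. It describes $W(y^{(e)}\zeta t)$ for all but finitely many $y$. It is therefore the polynomial of a chart for this family, and \eqref{partial} follows.

Next we use the gauge symmetry. Since ${\rm im}(Q) \subset U$, the operator $D_\mu$ preserves $U$ and fixes $V_0$ pointwise. We let it act on $\bigwedge^m U$ in the natural way. Fix $\lambda \in \C^\times$. The maps $z \mapsto p(z)D_{\lambda^n}$ and $z \mapsto p(\lambda^{(\kappa)}z)$ are both primitive. By Lemma \ref{symmetries} (iii), they define the same subspace of $U$ for generic $z$. Hence there is $\chi(\lambda) \in \C^\times$ with
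$$p(z)D_{\lambda^n} = \chi(\lambda)\, p(\lambda^{(\kappa)}z) \quad \mbox{for all } z.$$
A basis of $U$ consisting of eigenvectors of $Q$ gives a basis of $\bigwedge^m U$ on whose members $D_\mu$ acts by powers of $\mu$. Choose a monomial $z^a$ that occurs in one of the corresponding coordinates of $p$, and suppose that $D_\mu$ acts on this coordinate by $\mu^j$. Comparing coefficients gives $\chi(\lambda) = \lambda^{c_0}$, where $c_0 := nj - \sum_e \kappa(e)a(e)$ is an integer that does not depend on $\lambda$. Thus, for real $\lambda>0$ and generic $\zeta$,
\begin{equation} \label{gauge}
\log \|p(\zeta)D_{\lambda^n}\| = c_0 \log \lambda + \log \|p(\lambda^{(\kappa)}\zeta)\|.
\end{equation}

We differentiate \eqref{gauge} at $\lambda=1$. By \eqref{partial} and the chain rule, the right side gives $c_0 + \sum_e \kappa(e)\phi_e(\zeta t)$. For the left side, let $w_1,\dots,w_m$ be an orthonormal basis of $[p(\zeta)]$. For real $\mu$ we have
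$$\|p(\zeta)D_\mu\|^2 = \|p(\zeta)\|^2 \cdot \det\left( \delta_{ij} + (\mu^2-1)\langle w_iQ,w_j\rangle \right)_{i,j}.$$
So the left side gives $n\sum_i \langle w_iQ,w_i\rangle$. Since $Q$ vanishes on $V_0$, this sum is the trace of $P_{W(\zeta t)}Q$, which is $\beta(\zeta t)$. We conclude that $c(\zeta t) = c_0$.
\end{proof}

\begin{thm} \label{integral}
Let $\Gamma$ be a finitely generated group and let $A$ be a $k \times l$-matrix over $\C\Gamma_n$. Then
$$\dim_{L(\wG)} \ker\left(A \colon \ell^2(\wG)^k \to \ell^2(\wG)^l\right) \in \tfrac1n \Z.$$
\end{thm}
\begin{proof}
Let $f \in \Z\Gamma^d$ be non-zero, and choose a finite set $B$ containing the supports of $f$ and $\kappa$. By Fubini's theorem and Proposition \ref{local},
$$\int_X c(t)\,t^{f}\,dt = \int_X t^{f} \int_{(S^1)^B} c(\zeta t)\,\zeta^{f}\,d\zeta\,dt = 0.$$
So all non-trivial Fourier coefficients of $c$ vanish, and $c$ is almost everywhere constant. By Proposition \ref{local} and Fubini's theorem again, the constant is an integer. Now integrate \eqref{defc} over $X$. The terms involving $\phi$ cancel by Lemma \ref{flow}. Hence $n\int_X \beta \in \Z$, and Lemma \ref{symmetries} (i) gives the claim.
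\end{proof}

\begin{remark}
For finite $\Gamma$, the group $\Gamma_1$ gives rise to the generic crossed product, see \cite{snider}. The argument above is then a form of the classical proof, by top exterior powers, that the period of a Brauer class divides its index. The idea of extracting an integer from finite rank perturbations goes back to Linnell's proof of the Atiyah Conjecture for free groups \cite{linnell}.
\end{remark}

\section{Groups of homological dimension one}

We keep the notation of \eqref{relmod}. For every right $\Z\Gamma$-module $\cM$ we have
\begin{equation} \label{h2}
H_2(\Gamma,\cM) = \Tor_1^{\Z\Gamma}(\cM,I_\Gamma) = \ker\left(\cM \otimes_{\Z\Gamma} \cR \to \cM^d\right).
\end{equation}
In the next three lemmas, $\Gamma$ is generated by $s_1,\dots,s_d$ and $n \geq 1$ is an integer such that
\begin{equation} \label{hyp}
n \cdot H_2(\Gamma,\cM) = 0 \quad \mbox{for all right } \Z\Gamma\mbox{-modules } \cM.
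\end{equation}
For $n=1$, the first lemma is Villamayor's criterion for flatness \cite[Theorem 4.23]{lam}.

\begin{lem} \label{retract}
For any $x_1,\dots,x_m \in \cR$, there is a $\Z\Gamma$-linear map $\theta \colon \Z\Gamma^d \to \Z\Gamma^d$ with $\partial \circ \theta = n\partial$ and $\theta(x_i)=0$ for all $i$.
\end{lem}
\begin{proof}
Write $x_i = \sum_j x_{ij}e_j$. Let $\cM$ be the right module with generators $u_1,\dots,u_m$ and relations $\sum_i u_ix_{ij}=0$ for $1 \leq j \leq d$. The element $\sum_i u_i \otimes x_i$ lies in the kernel in \eqref{h2}, so it is annihilated by $n$. By right exactness of the tensor product, $\cM \otimes_{\Z\Gamma} \cR$ is the cokernel of the map $\cR^d \to \cR^m$ that sends $(y_j)_j$ to $(\sum_j x_{ij}y_j)_i$. Hence there are $y_1,\dots,y_d \in \cR$ with $nx_i = \sum_j x_{ij}y_j$ for all $i$. The map given by $\theta(e_j) := ne_j-y_j$ has the required properties.
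\end{proof}

Let $F$ be the free group on $d$ generators, and let $w \mapsto \bar w$ be the homomorphism $F \to \Gamma$ that sends them to $s_1,\dots,s_d$. The Fox derivative ${\rm D} \colon F \to \Z\Gamma^d$ sends the $j$-th generator to $e_j$ and satisfies
$${\rm D}(ww') = {\rm D}(w) + \bar w\, {\rm D}(w'), \qquad \partial\, {\rm D}(w) = \bar w-1.$$

\begin{lem} \label{lift}
Let $w_1,\dots,w_m \in F$ be trivial in $\Gamma$. There is a homomorphism $\psi \colon F \to \Gamma_n$ that lifts $F \to \Gamma$ and satisfies $\psi(w_i)=1$ for all $i$.
\end{lem}
\begin{proof}
The elements ${\rm D}(w_i)$ lie in $\cR$. Choose $\theta$ for them as in Lemma \ref{retract}, and put $\psi(w) := (\theta({\rm D}(w)),\bar w)$. This is a homomorphism to $\wG$ because $\theta$ is $\Z\Gamma$-linear. It takes values in $\Gamma_n$ because $\partial \circ \theta = n\partial$, and it is trivial on each $w_i$.
\end{proof}

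\begin{lem} \label{chain}
Let $x_1,\dots,x_r \in \Z\Gamma^d$ and $J_1,\dots,J_r \in M_d(\Z\Gamma)$. Suppose that $x_iJ_j=0$ for all $i<j$, and that $x_jJ_j \neq 0$ for all $j$. Then $r \leq nd$.
\end{lem}
\begin{proof}
Lift all entries to $\Z F$, obtaining vectors $\tilde x_i$ and matrices $\tilde J_j$. For $i<j$, the entries of $\tilde x_i \tilde J_j$ lie in the kernel of $\Z F \to \Z\Gamma$. So they lie in the two-sided ideal generated by $w_1-1,\dots,w_m-1$, for finitely many $w_1,\dots,w_m \in F$ that are trivial in $\Gamma$. Take $\psi$ as in Lemma \ref{lift}, and put $x_i' := \psi(\tilde x_i)$ and $J_j' := \psi(\tilde J_j)$. Then $x_i'J_j'=0$ for $i<j$. Moreover $x_j'J_j' \neq 0$, since its image over $\Z\Gamma$ is $x_jJ_j$.

For $1 \leq j \leq r$, let $K_j \subset \ell^2(\wG)^d$ be the kernel of the block matrix $(J_j' \ \cdots \ J_r')$, and let $K_{r+1} := \ell^2(\wG)^d$. Then $K_j \subset K_{j+1}$, and $x_j' \in K_{j+1} \setminus K_j$. By Property \eqref{faithful}, the dimensions of $K_1,\dots,K_{r+1}$ are strictly increasing. By Theorem \ref{integral}, they lie in $\frac1n\Z \cap [0,d]$. Hence $r \leq nd$.
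\end{proof}

We can now prove our main result.

\begin{thm} \label{main}
Let $\Gamma$ be any group.
\begin{enumerate}
\item[(i)] We have $\hd(\Gamma) \leq 1$ if and only if $\Gamma$ is locally free.
\item[(ii)] If there is an integer $n \geq 1$ that annihilates $H_2(\Gamma,\cM)$ for every module $\cM$, then every finitely generated subgroup of $\Gamma$ is virtually free.
\end{enumerate}
\end{thm}
\begin{proof}
A locally free group has homological dimension at most one, since homology commutes with directed unions. For the remaining assertions, assume \eqref{hyp}, with $n=1$ in case (i). By Shapiro's lemma this condition passes to subgroups. So we may assume that $\Gamma$ is generated by $s_1,\dots,s_d$.

We claim that there is a $\Z\Gamma$-linear map $\theta \colon \Z\Gamma^d \to \Z\Gamma^d$ with $\partial \circ \theta = n\partial$ and $\theta(\cR)=0$. Suppose not. We start with $\theta_1 := n \cdot {\rm id}$. Given $\theta_j$ with $\partial \circ \theta_j = n\partial$, there is then some $x_j \in \cR$ with $\theta_j(x_j) \neq 0$. Lemma \ref{retract} provides $\theta_{j+1}$ with $\partial \circ \theta_{j+1} = n\partial$ that annihilates $x_1,\dots,x_j$. After $nd+1$ steps, the vectors $x_j$ and the matrices of the $\theta_j$ contradict Lemma \ref{chain}. This proves the claim.

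The map $\theta$ induces a $\Z\Gamma$-linear map $I_\Gamma \to \Z\Gamma^d$ whose composition with $\partial$ is multiplication by $n$. If $n=1$, then $I_\Gamma$ is projective, and $\Gamma$ is free by Stallings' theorem \cite{stallings}. In general, the augmentation ideal of $\Q\Gamma$ is projective. By Dunwoody's theorem \cite{dunwoody}, a finitely generated group with this property is virtually free.
\end{proof}

\begin{cor}
An amenable group has homological dimension at most one if and only if it is isomorphic to a subgroup of $\Q$.
\end{cor}
\begin{proof}
An amenable locally free group is torsionfree and locally cyclic, and these groups are precisely the subgroups of $\Q$.
\end{proof}

The theorem also has a consequence whose statement involves no homology.

\begin{cor}
Let $G$ be a locally free group and let $P$ be a perfect normal subgroup. Then $G/P$ is locally free.
\end{cor}
\begin{proof}
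The group $P$ is perfect and locally free, so $H_q(P,\Z)=0$ for all $q \geq 1$. If $\cM$ is a $\Z[G/P]$-module, then $H_q(P,\cM)=0$ for all $q \geq 1$ by the universal coefficient theorem. The Lyndon-Hochschild-Serre spectral sequence now gives $H_2(G/P,\cM) = H_2(G,\cM) = 0$.
\end{proof}

\begin{remark}
By the transfer, \eqref{hyp} holds whenever $\Gamma$ has a free subgroup of index $n$. So Theorem \ref{main} (ii) characterizes the virtually free groups among the finitely generated ones. It is essential that $n$ does not depend on $\cM$. The lamplighter group $\Z/2\Z \wr \Z$ has homological dimension one over $\Q$, so all its second homology groups are torsion groups, but it is not virtually free.
\end{remark}

\section{Groups of cohomological dimension two}

We apply Theorem \ref{main} to kernels of homomorphisms onto $\Z$. Let $\Gamma$ be a finitely generated group with an epimorphism $\deg \colon \Gamma \to \Z$. Let $K$ be its kernel, and let $\tau \in \Gamma$ have degree one. The \emph{Novikov ring} $\cN \supset \Z\Gamma$ consists of the formal series $\sum_{i \geq i_0} a_i\tau^i$ with $i_0 \in \Z$ and $a_i \in \Z K$. Novikov rings were used for related questions by Kochloukova \cite{kochloukova} and Bieri \cite{bierideficiency}. The principle that vanishing of top-degree Novikov homology or cohomology lowers the dimension of $K$ is developed by Fisher \cite{fisher} and Fisher-Linton \cite{fisherlinton}. We include the short arguments that we need.

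\begin{lem} \label{novikov}
Let $A$ be a $k \times l$-matrix over $\Z\Gamma$ that is injective on $\ell^2(\Gamma)^k$. Then $A$ is injective on $\cN^k$.
\end{lem}
\begin{proof}
Suppose that $xA=0$ for some non-zero $x \in \cN^k$. After multiplying from the left by a power of $\tau$, we may assume that the lowest term of $x$ has degree zero. Let $\varepsilon>0$ be the $L(K)$-dimension of the closed $K$-invariant subspace generated by this term. Choose an integer $C \geq 1$ such that all group elements occurring in $A$ have degree in $[-C,C]$.

Let $N \geq 1$. For $0 \leq j<N$, let $y_j \in \Z\Gamma^k$ be the part of $\tau^jx$ in degrees less than $N$. Let $V_j \subset \ell^2(\Gamma)^k$ be the closed $K$-invariant subspace generated by $y_j,\dots,y_{N-1}$, and let $V_N := 0$. The projection onto degree $j$ annihilates $V_{j+1}$, and the closure of the image of $V_j$ has $L(K)$-dimension $\varepsilon$. By Property \eqref{additive}, we get $\dim_{L(K)} V_0 \geq N\varepsilon$.

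On the other hand, $y_jA = (y_j-\tau^jx)A$ is supported in degrees from $N-C$ to $N+C-1$. So $A$ maps $V_0$ injectively to a space of $L(K)$-dimension $2Cl$. Thus $N\varepsilon \leq 2Cl$ for every $N$, which is impossible.
\end{proof}

\begin{thm} \label{hnn}
Let $H$ be a finitely generated group, let $\varphi \colon H \to H$ be an injective endomorphism, and let $\Gamma = \langle H,\tau \mid \tau^{-1}h\tau = \varphi(h), \ h \in H \rangle$. The following are equivalent:
\begin{enumerate}
\item[(i)] The group $H$ is free.
\item[(ii)] We have $\cd(\Gamma) \leq 2$ and $\beta_2^{(2)}(\Gamma)=0$.
\end{enumerate}
\end{thm}
\begin{proof}
If $H$ is free, then the mapping torus of a self-map of a finite graph is a classifying space for $\Gamma$. It is two-dimensional, and its $\ell^2$-Betti numbers vanish by \cite[Theorem 1.39]{luck}.

Assume (ii). Define $\deg$ by $\deg(\tau)=1$ and $\deg(H)=0$. We use the sequence \eqref{relmod} for generators $h_1,\dots,h_m,\tau$ of $\Gamma$, where $h_1,\dots,h_m$ generate $H$ and $d=m+1$. Since $\cd(\Gamma) \leq 2$, the module $\cR$ is projective. The kernel of $L(\Gamma) \otimes_{\Z\Gamma} \cR \to L(\Gamma)^d$ has dimension $\beta_2^{(2)}(\Gamma)=0$, so it vanishes by Property \eqref{modules}.

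Choose $\cR'$ such that $\cF := \cR \oplus \cR'$ is free. The inclusions $\cR \subset \Z\Gamma^d$ and $\cR' \subset \cF$ give a map of free modules $\cF \to \Z\Gamma^d \oplus \cF$, which is injective after tensoring with $L(\Gamma)$. Its restriction to the span of any $k$ basis vectors is given by a finite matrix that is injective on $L(\Gamma)^k$. This matrix is injective on $\ell^2(\Gamma)^k$, since it annihilates the rows of the projection onto its kernel. By Lemma \ref{novikov} it is injective on $\cN^k$. It follows that the natural map
$$\iota \colon \cN \otimes_{\Z\Gamma} \cR \to \cN^d$$
is injective.

Let ${\rm pr} \colon \cN^d \to \cN^m$ omit the coordinate belonging to $\tau$. The image of $\iota$ lies in the kernel of $\partial \colon \cN^d \to \cN$, and $\tau-1$ is invertible in $\cN$. Hence ${\rm pr} \circ \iota$ is injective. Write $\varphi(h_j)$ as a word $w_j$ in $h_1,\dots,h_m$. The elements ${\rm D}(h_j\tau) - {\rm D}(\tau w_j)$ lie in $\cR$. Their images under ${\rm pr}$ are the rows of a matrix $1-\tau Y$ with $Y \in M_m(\Z H)$. This matrix has the inverse $\sum_{i \geq 0} (\tau Y)^i$ over $\cN$. So ${\rm pr} \circ \iota$ is bijective, and $\iota$ is split injective. By \eqref{h2}, the group $H_2(\Gamma,\cM')$ vanishes for every right $\cN$-module $\cM'$.

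Now let $\cM$ be a right $\Z K$-module. The natural map $\cM \otimes_{\Z K} \Z\Gamma \to \cM \otimes_{\Z K} \cN$ is injective, because taking the coefficient of $\tau^i$ is a left $\Z K$-linear map $\cN \to \Z K$. Since $H_3(\Gamma,-)=0$, the functor $H_2(\Gamma,-)$ preserves injections. Using Shapiro's lemma, we obtain
$$H_2(K,\cM) = H_2(\Gamma,\cM \otimes_{\Z K} \Z\Gamma) \subset H_2(\Gamma,\cM \otimes_{\Z K} \cN) = 0.$$
Thus $\hd(K) \leq 1$. By Theorem \ref{main}, the finitely generated subgroup $H \subset K$ is free.
\end{proof}

We come to the application to amenable groups. Recall that a finitely generated group is of type $\FP_2$ if the module $\cR$ in \eqref{relmod} is finitely generated. This holds for all finitely presented groups. The reduction to an ascending HNN extension in the following proof is taken from Degrijse \cite{degrijse}. He then needs the Zero Divisor Conjecture to show that the base group is of type $\FP_2$, and Theorem \ref{hnn} replaces this step.

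\begin{thm} \label{amenable}
Let $\Gamma$ be an amenable group of type $\FP_2$ with $\cd(\Gamma) \leq 2$. Then $\Gamma$ is trivial, infinite cyclic, or isomorphic to $BS(1,k)$ for some $k \neq 0$. In particular, $\Gamma$ is solvable and can be generated by two elements.
\end{thm}
\begin{proof}
Suppose that $\Gamma$ is non-trivial. It is torsionfree, hence infinite, so all its $\ell^2$-Betti numbers vanish by the theorem of Cheeger-Gromov \cite{cg}. The module $\cR$ is finitely generated and projective. Computing the $\ell^2$-Euler characteristic from the resolution $0 \to \cR \to \Z\Gamma^d \to \Z\Gamma \to \Z \to 0$ shows that $L(\Gamma) \otimes_{\Z\Gamma} \cR$ has dimension $d-1$.

Amenable groups satisfy the Bass Conjecture \cite{bcm}: the Hattori-Stallings rank of a finitely generated projective $\Z\Gamma$-module is supported at the identity. Consequently the abelian group $\Z \otimes_{\Z\Gamma} \cR$ has rank $d-1$ as well. The group $H_1(\Gamma,\Z)$ is the cokernel of $\Z \otimes_{\Z\Gamma} \cR \to \Z^d$, so $\Gamma$ maps onto $\Z$.

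By \cite[Theorem A]{bs}, a group of type $\FP_2$ that maps onto $\Z$ is an HNN extension of a finitely generated group $H$. Since $\Gamma$ contains no non-abelian free subgroup, one of the two associated subgroups equals $H$. So Theorem \ref{hnn} applies, and $H$ is free. Being amenable, $H$ is trivial or infinite cyclic. In the first case $\Gamma \cong \Z$, and in the second case $\Gamma \cong BS(1,k)$.
\end{proof}

An amenable group with $m$ generators and $m-1$ relations has cohomological dimension at most two \cite[Lemma 8.4]{ct}. So Theorem \ref{amenable} shows that the classification of these groups in \cite[Theorem 8.7]{ct} holds with ``amenable'' in place of ``elementary amenable''. It also reduces the classification of all finitely generated amenable groups of cohomological dimension two to the following question, which we leave open.

\begin{question}
Is every finitely generated amenable group of cohomological dimension two of type $\FP_2$?
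\end{question}

By Theorem \ref{main}, a counterexample would have homological dimension two. By \cite{degrijse}, its integral group ring would contain zero-divisors, so it would also give a negative answer to \cite[Question 2.1]{ct}.

\end{document}
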